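\documentclass[reqno]{amsart}
\usepackage{amsfonts,amssymb}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\e}{\varepsilon}
\newcommand{\U}{\mathbf U}
\newcommand{\W}{\mathbf W}
\newcommand{\F}{\mathbf F}
\newcommand{\G}{\mathbf G}
\newcommand{\X}{\mathbf X}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sP}{\mathsf P}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\hn}{\widehat\nabla}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ini}{\mathrm{in}}

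\begin{document}

\title[Water waves over large topography]{Large time existence and rigid-lid limit of the water wave equations over large topography}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Water waves, large topography, vorticity, uniform estimates, rigid-lid limit}
\subjclass[2020]{76B15, 35Q31, 35B25}

\begin{abstract}
We consider gravity water waves without surface tension, in one or two horizontal dimensions, over a smooth bottom whose variations are comparable to the depth. We first prove that waves of relative amplitude $\e$, with or without vorticity, exist for a time of order $1/\e$, uniformly in the shallowness parameter. We then show that, on this time scale and for ill-prepared data, the velocity converges as $\e\to0$ to a solution of the Euler equations with a rigid lid, or of the lake equations if the shallowness parameter also tends to zero.
\end{abstract}

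\maketitle

\section{Introduction}

A layer of ideal fluid between a fixed bottom $y=-h(x)$ and a free surface $y=\zeta(t,x)$, with $x\in\R^d$ ($d=1,2$), moves according to
\[
\partial_t\U+\U\cdot\nabla_{x,y}\U+\nabla_{x,y}p=-g\mathbf e_y,\qquad \nabla_{x,y}\cdot\U=0 .
\]
Here $\U=(V,w)$ is the velocity, $p$ the pressure and $g$ the acceleration of gravity. Both boundaries are material surfaces, and $p=0$ on the upper one.

Let $a$, $H$ and $L$ be the typical amplitude, depth and wavelength, and put
\[
\e=a/H,\qquad \mu=H^2/L^2,\qquad \nu=\sqrt\mu .
\]
We measure $x$ in units of $L$, $y$ and $h$ in units of $H$, $\zeta$ in units of $a$, time in units of $L/\sqrt{gH}$, and $\U$ in units of $\e\sqrt{gH}$. We write the pressure as $gH(\e p-y)$. With $\nabla=\nabla_x$ and $\nabla_\nu=(\nabla,\nu^{-1}\partial_y)$, the equations in $\Omega_t=\{-h<y<\e\zeta\}$ become
\begin{align}
&\partial_t\U+\e\U\cdot\nabla_\nu\U+\nabla_\nu p=0,\qquad \nabla_\nu\cdot\U=0 &&\text{in }\Omega_t,\label{E1}\\
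&\partial_t\zeta+\e V\cdot\nabla\zeta=\nu^{-1}w,\qquad p=\zeta &&\text{on }y=\e\zeta,\label{E2}\\
&\nu^{-1}w+V\cdot\nabla h=0 &&\text{on }y=-h.\label{E3}
\end{align}

Nonlinear effects need a time of order $1/\e$ to develop. In the variable $\tau=\e t$ the system is a singular limit problem, in which surface waves play the part of sound waves and $\e$ that of the Mach number. Formally, as $\e\to0$, the velocity solves the Euler equations under a rigid lid,
\begin{equation}\label{lid}
\partial_\tau\bar\U+\bar\U\cdot\nabla_\nu\bar\U+\nabla_\nu\pi=0,\qquad \nabla_\nu\cdot\bar\U=0\quad\text{in }\Omega_*=\{-h<y<0\},
\end{equation}
with $\bar\U$ tangent to $\partial\Omega_*$. If $\mu\to0$ as well, one expects the lake equations
\begin{equation}\label{lake}
\partial_\tau v+v\cdot\nabla v+\nabla\pi=0,\qquad \nabla\cdot(hv)=0\quad\text{in }\R^d .
\end{equation}
Our purpose is to prove that solutions exist up to times of order $1/\e$, uniformly in $\mu$ and with no smallness condition on $\nabla h$, and then to justify both limits.

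We recall what is known. Local well-posedness in Sobolev spaces was proved by Wu \cite{Wu} for irrotational flows of infinite depth and by Lannes \cite{L05} over an uneven bottom. Estimates uniform in $\mu$ were obtained by Alvarez-Samaniego and Lannes \cite{AL} and by Iguchi \cite{Ig}. If $\beta$ is the relative size of the bottom variations, the resulting existence time is of order $1/\max(\e,\beta)$; see \cite[Chapter 4]{Lbook}. Castro and Lannes \cite{CL} extended the uniform theory to flows with vorticity over a flat bottom, and M\'elinand \cite{Mel} allowed an uneven bottom, again with a time limited by $1/\beta$. For large topography, $\beta\sim1$, these results give only a time of order one. The reason is that spatial derivatives do not commute with the linearized equations.

The same obstruction occurs in the low Mach number limit of non-isentropic fluids. M\'etivier and Schochet \cite{MS} overcame it by estimating powers of the penalized operator, together with a weighted curl. For ideal magnetohydrodynamics this splitting leaves coupling terms that lose a derivative. The idea of Jiang, Ju and Li \cite{JJL} is to take an \emph{even} power, which acts diagonally, and to give all the other unknowns the \emph{same} principal weight, so that those terms cancel.

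For large topography, Bresch and M\'etivier \cite{BM} reached the time $1/\e$ for the Saint-Venant system and derived \eqref{lake} from it. Oliver \cite{Ol} had derived \eqref{lake} from \eqref{lid}. The closest result to ours is that of M\'esognon-Gireau \cite{MG}, who reached the time $1/\e$ for irrotational water waves \emph{with surface tension}. His proof uses time derivatives, and surface tension is needed to close the estimates. Large time well-posedness of the water wave system over a non-flat bottom is recorded as an open problem in \cite[Section 1]{Fr}, which refers to \cite{Lbook,MG,Du}. We know of no later solution. We solve this problem without surface tension, and we also allow vorticity.

We impose the initial condition
\begin{equation}\label{E4}
(\zeta,\U)|_{t=0}=(\zeta^\ini,\U^\ini),
\end{equation}
where $\nabla_\nu\cdot\U^\ini=0$ and $\U^\ini$ satisfies \eqref{E3}. We measure solutions by
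\[
\mathfrak M(t)=|\zeta(t)|_{H^N(\R^d)}+\|\U(t)\|_{L^2(\Omega_t)}+\|\nabla_\nu\U(t)\|_{H^{N-1}(\Omega_t)} .
\]

\begin{thm}\label{main}
Let $N\ge16$ be even, and let $h-1\in H^\infty(\R^d)$ with $\inf h>0$. There is a constant $C_*=C_*(h,N)$, and for every $M_0>0$ there are $T>0$ and $\e_0>0$, such that the following holds. If $0<\e\le\e_0$, $0<\mu\le1$ and $\mathfrak M(0)\le M_0$, then \eqref{E1}--\eqref{E3}, \eqref{E4} has a unique solution on $[0,T/\e]$ with $\mathfrak M$ bounded, and
\begin{equation}\label{bound}
\mathfrak M(t)\le C_*\,\mathfrak M(0),\qquad 0\le t\le T/\e .
\end{equation}

Now take a sequence of such solutions with $\e\to0$ and $\nu\to\nu_*\in[0,1]$, and extend the velocities by zero to $\R^{d+1}$. Assume that $\U^\ini$ converges weakly in $L^2$ to $\bar\U^\ini=(\bar V^\ini,\bar w^\ini)$. Then, as functions of $\tau=\e t$, we have $\zeta\rightharpoonup0$ and $\U\rightharpoonup\bar\U$ weakly-$*$ in $L^\infty(0,T;L^2)$, where $\bar\U$ is determined as follows.
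\begin{enumerate}
\item If $\nu_*>0$, it is the unique solution in $L^\infty(0,T;H^N(\Omega_*))$ of \eqref{lid}, with $\nu=\nu_*$, whose initial value is the Leray projection of $\bar\U^\ini$.
\item If $\nu_*=0$, then $\bar V^\ini$ does not depend on $y$ in $\Omega_*$, and $\bar\U=(v,0)$ there. Here $v$ is the unique solution in $L^\infty(0,T;H^N(\R^d))$ of \eqref{lake} whose initial value is the $L^2(h\,dx)$-orthogonal projection of $\bar V^\ini$ on $\{\nabla\cdot(hv)=0\}$.
\end{enumerate}
\end{thm}

The main work is the estimate \eqref{bound}, for which we carry the idea of \cite{JJL} over to the free surface. Let $\N$ be the Dirichlet--Neumann operator of $\Omega_*$, divided by $\mu$. The square of the penalized operator acts on $\zeta$ as $-\N$. The order of $\N$ changes from two to one at frequencies of size $1/\nu$, so its powers do not control a fixed Sobolev norm. We use instead
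\[
\K=\N+\mu\N^2 .
\]
This is a polynomial in even powers of the penalized operator, and we show that it is an elliptic pseudodifferential operator of order two, uniformly in $\mu$.

We apply the same scalar operator $(1+\K)^{N/2}$ to the surface and, at each level, to the whole velocity. The terms that lose derivatives then cancel, as they do for constant coefficient derivatives. A quadratic term of size one remains. Because $\K$ commutes with $\N$, this term is, up to $O(\e)$, the time derivative of a quadratic form of lower order.

The flattening of the domain and the good unknown of Alinhac \cite{Al} are used as in \cite{L05,CL,MR}. Energies built from powers of a Dirichlet--Neumann operator appear in the work of Shatah and Zeng \cite{SZ}. The new ingredients are Lemmas \ref{Lell} and \ref{Lcor} and the precise remainder in Lemma \ref{Ltop}. No theorem of \cite{JJL} is used.

\begin{rem}
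The bound on $\mathfrak M(0)$ allows surface waves of order one and vorticity of order one, in the scaling of \cite{CL}; in particular the vertical shear $\partial_yV$ is $O(\nu)$. Irrotational flows are included. For $\e\ge\e_0$ the times $1$ and $1/\e$ are comparable, so that range is already covered by \cite{Lbook,Mel}, under the usual depth and Rayleigh--Taylor conditions.
\end{rem}

\begin{rem}
The constants depend on the bottom only through $\inf h$ and finitely many norms $\|\partial^\alpha h\|_{L^\infty}$. We have not tried to lower $N$. The time $1/\e$ is the natural limit for a bound uniform in $\mu$, since smooth solutions of the Saint-Venant system may break on that time scale even when $h\equiv1$.
\end{rem}

\emph{Notation.} Let $S=\R^d\times(-1,0)$, with vertical variable $z$, and $\hn=(\nabla,\nu^{-1}\partial_z)$. The product in $L^2(\R^d)$ is $\langle\cdot,\cdot\rangle$. Unlabelled integrals are over $S$, and $(\X,\X')_h=\int h\,\X\cdot\X'$. Put $m(\xi)=\langle\nu\xi\rangle$. The space $H^{s,b}$ has the norm
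\[
|f|_{s,b}=|\langle D\rangle^sm(D)^bf|_{L^2(\R^d)},
\]
and $Y^{s,b}=L^2(-1,0;H^{s,b})$ has the norm $\|\cdot\|_{s,b}$. We drop the index $b$ when it is zero. Since $\nu\langle\xi\rangle\le m\le\langle\xi\rangle$,
\begin{equation}\label{emb}
\|f\|_{s-1,b+1}\le\|f\|_{s,b},\qquad \nu\|f\|_{s+1,b-1}\le\|f\|_{s,b}.
\end{equation}
We also set $[f]=\sup_z|f(\cdot,z)|_{N-5}$. Constants $C$ depend only on $h$ and $N$, and $C(\cdot)$ denotes increasing functions with the same dependence.

Section 2 contains the uniform estimates and the existence part of Theorem \ref{main}. Section 3 contains the passage to the limit.

\section{Uniform estimates}

We first move to the strip. Fix a real even $\chi\in C_c^\infty(\R^d)$ equal to $1$ near the origin, and set
\[
y=\sigma(t,x,z)=zh+\e\eta,\qquad \eta=(1+z)\chi(z\nu D)\zeta,\qquad J=\partial_z\sigma .
\]
This maps $S$ onto $\Omega_t$, and it is a diffeomorphism when $\e|\zeta|_{N-1}$ is small. We keep the same names for functions pulled back to $S$. Then $\nabla_\nu=\sA\hn$, where
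\[
\sC=\begin{pmatrix}I&\nu\nabla\sigma\\0&J\end{pmatrix},\quad \sA=\sC^{-1},\quad
\sB=J\sA^T=\begin{pmatrix}JI&0\\-\nu\nabla\sigma^T&1\end{pmatrix},\quad \sP=\sB\sA .
\]
Note that $\sB^T\sC=J$. An index $0$ on these matrices means that $\e=0$. The matrices so obtained are bounded with all their derivatives, and $\sP_0$ is positive definite, uniformly in $\nu$.

Put $\F=\sB\U$, $\W=\nabla_\nu p$ and $\G=\nu^{-1}\partial_z\U$, and let $W_y$ be the last component of $\W$. The system becomes
\begin{gather}
D_t\U+\W=0,\qquad D_t=\partial_t+\e V\cdot\nabla+\e c\,\partial_z,\qquad p|_{z=0}=\zeta,\label{mom}\\
Jc=\nu^{-1}w-\partial_t\eta-V\cdot\nabla\sigma,\label{defc}\\
\int\F\cdot\hn\varphi=\langle\partial_t\zeta,\varphi|_{z=0}\rangle\qquad\text{for all }\varphi\in H^1(S).\label{weak}
\end{gather}
We have $c=0$ on $\partial S$ and $\partial_tJ+\e\nabla\cdot(JV)+\e\partial_z(Jc)=0$. Hence
\begin{equation}\label{transp}
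\frac d{dt}\int Jf=\int JD_tf .
\end{equation}
The Rayleigh--Taylor coefficient is $\fa=1-\e\nu W_y|_{z=0}$. Finally, let
\[
\M_k=|\zeta|_k+\|\U\|_{L^2(S)}+\|\hn\U\|_{H^{k-1}(S)},\qquad \M=\M_N .
\]
When $\e|\zeta|_N$ is small, the chain rule shows that $\M$ and $\mathfrak M$ are equivalent, with constants depending only on $h$ and $N$.

We use the local theory of \cite{CL,Mel} only for fixed $\e$ and $\mu$, in the following form. \emph{Suppose that $\mathfrak M(0)$ is finite, and that the depth and $\fa$ have positive lower bounds at $t=0$. Then there is a unique solution with $\mathfrak M$ bounded, on an interval whose length is bounded below in terms of these three quantities.} Those papers use as unknowns the surface, a surface potential and the vorticity, with an energy that is equivalent to $\mathfrak M$ for fixed parameters.

The existence part of Theorem \ref{main} thus reduces to an a priori estimate.

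\begin{thm}\label{apriori}
There are $C_0\ge1$ and a function $C(\cdot)$ with the following property. Consider a solution on $[0,t_1]$ for which $\M$ is bounded and $\M_{N-1}\le K$. If $\e C(K)\le1$, then the depth is at least $\frac12\inf h$, $\fa\ge\frac12$, and
\[
\M(t)\le C_0\,\M(0)\,e^{\e tC(K)},\qquad 0\le t\le t_1 .
\]
\end{thm}

Indeed, let $\M(0)\le M_1$, and take $K=4C_0M_1$, $\e\le1/C(K)$ and $T=\log2/C(K)$. The conditions on the depth and on $\fa$ hold initially by Lemma \ref{Lbas} below. The function $\M_{N-1}$ is continuous in time, by interpolation. As long as $\M_{N-1}\le K$ and $t\le T/\e$, the theorem gives $\M\le2C_0\M(0)\le K/2$. So the solution continues up to $T/\e$ and satisfies \eqref{bound}.

In the rest of this section we prove Theorem \ref{apriori}.

Let $\Psi^{s,b}$ be the class of pseudodifferential operators in $x$ whose symbols satisfy
\[
\|\partial_x^\beta\partial_\xi^\gamma a(x,\xi)\|\le C_{\beta\gamma}\langle\xi\rangle^{s-|\gamma|}m(\xi)^b
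\]
uniformly in $\nu\in(0,1]$, and write $\Psi^s=\Psi^{s,0}$. Symbols may take values in the bounded operators between the Hilbert spaces $\mathbb C^k$ and $L^2(-1,0)^k$. A scalar operator acts on functions on $S$ for each fixed $z$. We use three standard facts. In each of them the constants depend on finitely many seminorms.
\begin{itemize}
\item[(F1)] Operators in $\Psi^{s,b}$ map $H^{s+s',b+b'}$ to $H^{s',b'}$. The classes are stable under adjoints, and indices add under composition. In a commutator with a scalar operator the first index drops by one. See \cite[Chapter 18]{Ho}; the weights $\langle\xi\rangle^sm^b$ are temperate uniformly in $\nu$.
\item[(F2)] If $\operatorname{ad}_x^\gamma\operatorname{ad}_\partial^\beta A$ maps $H^s$ to $H^{s+|\gamma|}$ for all $s,\beta,\gamma$, then $A\in\Psi^0$ (Beals \cite{Be}). The operator-valued case follows by taking matrix coefficients.
\item[(F3)] If $A\in\Psi^0$ is scalar and $f\in W^{1,\infty}$, then $[A,f]$ maps $L^2$ to $H^1$ and $H^{-1}$ to $L^2$, with norm at most $C\|f\|_{W^{1,\infty}}$ (Coifman and Meyer; see \cite[Section 3.6]{Ta}).
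\end{itemize}

\begin{lem}\label{Lprod}
Functions in $W^{1,\infty}(\R^d)$ are multipliers of $H^{0,\pm1/2}$, $H^{1,-1/2}$ and $H^{-1,1/2}$, uniformly in $\nu$. Let $s\in\{N-1,N\}$ and $b\in\{0,\pm\frac12\}$. Then
\begin{equation}\label{prod}
\|fg\|_{s,b}\le C\big([f]\|g\|_{s,b}+[g]\|f\|_{s,b}\big),\qquad \|\Phi(x,z,f)\|_{s,b}\le C([f])\|f\|_{s,b},
\end{equation}
where $\Phi$ is smooth, has bounded derivatives, and vanishes at $f=0$. If $\D\in\Psi^N$ is scalar and $(s,b)$ is $(N-1,0)$ or $(N,-\frac12)$, then
\begin{equation}\label{leib}
\|\D(fg)-f\D g-g\D f\|_{s-N+1,b}\le C\big([f]\|g\|_{s,b}+[g]\|f\|_{s,b}\big).
\end{equation}
\end{lem}

\begin{proof}
The norm of $H^{s,1}$ is equivalent to $|f|_s+\nu|f|_{s+1}$. By interpolation and duality, an operator bounded on $H^s$ and $H^{s+1}$ is therefore bounded on $H^{s,1/2}$ and $H^{s+1,-1/2}$. The same holds for operators gaining one derivative. This proves the first claim. It also shows that the commutator in (F3) maps $H^{0,-1/2}$ to $H^{1,-1/2}$.

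In the Leibniz or Fa\`a di Bruno expansion of a derivative of order at most $N$, every factor but one carries at most $N/2$ derivatives. Since $N-5\ge N/2+3$, these factors are bounded in $W^{1,\infty}$ by $[\cdot]$. This gives \eqref{prod}.

Write $\D=\sum_{|\alpha|\le N}A_\alpha\partial^\alpha$ with $A_\alpha\in\Psi^0$. The term $\alpha=0$ is harmless. For $\alpha\ne0$, the contribution to \eqref{leib} is
\[
A_\alpha\big(\partial^\alpha(fg)-f\partial^\alpha g-g\partial^\alpha f\big)+[A_\alpha,f]\partial^\alpha g+[A_\alpha,g]\partial^\alpha f .
\]
In the first term no factor carries more than $N-1$ derivatives. The other two terms gain one derivative by (F3).
\end{proof}

Next we describe the linearized problem. For $\X\in L^2(S)^{d+1}$ let $\Pi\X=\hn\varphi$, where $\varphi\in H^1(S)$ vanishes at $z=0$ and
\[
\int\sP_0\hn\varphi\cdot\hn\varphi'=\int\X\cdot\hn\varphi'\qquad\text{whenever }\varphi'|_{z=0}=0 .
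\]
Define
\[
\cH=(1-\Pi\sP_0)\hn\chi(z\nu D),\qquad \T=\sA_0\cH,\qquad \N=\cH^*\sP_0\cH .
\]
Thus $\cH\psi=\hn\phi$, where $\phi$ is the harmonic extension of $\psi$ to $\Omega_*$ with the Neumann condition at the bottom. Also $(\T\psi,\T\psi')_h=\langle\N\psi,\psi'\rangle$. Let $\Q$ be the $(\cdot,\cdot)_h$-orthogonal projection on the closure of $\T(H^\infty)$.

\begin{lem}\label{Llin}
\begin{enumerate}
\item $\Pi\in\Psi^0$, and $\cH=\cH'\nabla$ with $\cH'\in\Psi^{0,-1/2}$. Hence $\cH,\T\in\Psi^{1,-1/2}$ and $\N\in\Psi^{2,-1}$.
\item There is $\mathcal J\in\Psi^{0,1/2}$ with $\mathcal J\cH=\nabla$.
\item $\Q$ is bounded on every $Y^s$, uniformly in $\nu$. If $\X\in Y^s$ for all $s$, then $\Q\X$ is a limit, in every $Y^s$, of fields $\T\psi$ with $\psi\in H^\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The operator $\Pi$ is symmetric, and it is bounded on $Y^0$ by the Lax--Milgram theorem. Difference quotients give
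\begin{equation}\label{dPi}
[\partial_j,\Pi]=-\Pi(\partial_j\sP_0)\Pi .
\end{equation}
By induction, duality and interpolation, $\Pi$ is bounded on every $Y^s$.

Let $\mathcal V^s$ be the space of functions vanishing at $z=0$, with norm $\|\hn\varphi\|_s$, and let $\mathcal W^s$ be the dual of $\mathcal V^{-s}$. We have just shown that $B=\hn^*\sP_0\hn$ is an isomorphism from $\mathcal V^s$ to $\mathcal W^s$, uniformly in $\nu$, and $\Pi=\hn B^{-1}\hn^*$. Poincar\'e's inequality in $z$ gives
\begin{equation}\label{poinc}
\|\varphi\|_{s+1,b}\le C\|\hn\varphi\|_{s,b}\qquad\text{if }\varphi|_{z=0}=0 .
\end{equation}

Now $\operatorname{ad}_{x_j}\hn$ is multiplication by a constant vector. By \eqref{poinc} it maps $\mathcal V^s$ to $Y^{s+1}$. By duality, $\operatorname{ad}_{x_j}\hn^*$ maps $Y^s$ to $\mathcal W^{s+1}$. Further commutators with $x$ annihilate these two operators, and $\operatorname{ad}_\partial$ only differentiates $\sP_0$. Moreover
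\[
\operatorname{ad}B^{-1}=-B^{-1}(\operatorname{ad}B)B^{-1}.
\]
For $\operatorname{ad}_x$ this identity and its iterates are justified by differentiating $(e^{-ik\cdot x}Be^{ik\cdot x})^{-1}$ at $k=0$; the operator being inverted is a polynomial in $k$. So each $\operatorname{ad}_x$ gains one derivative, and (F2) gives $\Pi\in\Psi^0$.

For any $\chi_1\in C_c^\infty$, the function $\chi_1(z\nu\xi)$ is supported where $|z|\nu\langle\xi\rangle\le C$. For fixed $\xi$ this is a set of values of $z$ of measure at most $C/m$. Hence
\begin{equation}\label{ext}
\chi_1(z\nu D)\in\Psi^{0,-1/2}.
\end{equation}
Since $\hn\chi(z\nu D)\psi=(\chi(z\nu D)\nabla\psi,\ (\nabla\chi)(z\nu D)\cdot D\psi)$, the remaining claims in (1) follow.

(2) Let $\theta=(1+z)\chi(z\nu D)$. For any $\phi$,
\[
\nabla\phi|_{z=0}=\int_{-1}^0\big((\partial_z\theta)\nabla\phi+\nu\theta\nabla(\nu^{-1}\partial_z\phi)\big)\,dz=:\mathcal J\hn\phi .
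\]
We have $\mathcal J\in\Psi^{0,1/2}$ by \eqref{ext}, because $\nu\nabla\in\Psi^{0,1}$.

(3) Define $\Pi'$ like $\Pi$, but using the $L^2$ closure of all gradients $\hn\phi$, $\phi\in H^1(S)$. This space is invariant under horizontal translations. So $\Pi'$ satisfies \eqref{dPi} and is bounded on every $Y^s$. Now
\[
\Q=\sA_0(\Pi'-\Pi)\sB_0=\sA_0(1-\Pi\sP_0)\Pi'\sB_0 ,
\]
which gives the bounds. The Fourier truncation of $\Pi'\sB_0\X$ to $k^{-1}\le|\xi|\le k$ is a gradient $\hn\phi_k$ with $\phi_k|_{z=0}\in H^\infty$. Since $\sA_0(1-\Pi\sP_0)\hn\phi_k=\T(\phi_k|_{z=0})$, the last claim follows by letting $k\to\infty$.
\end{proof}

The following operator replaces the derivatives of order $N$.

\begin{lem}\label{Lell}
Let $\K=\N+\mu\N^2$ and $\D_*=(1+\K)^{N/2}$. Then $\D_*\in\Psi^N$ is real and symmetric, it commutes with $\N$, and
\begin{equation}\label{ell}
|f|_N\le C\big(|\D_*f|_0+|f|_0\big).
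\end{equation}
\end{lem}

\begin{proof}
Since $\N\in\Psi^{2,-1}$, we have $\N\in\Psi^2$ and $\nu\N\in\Psi^1$. Thus $\K\in\Psi^2$, and only \eqref{ell} needs proof.

By Lemma \ref{Llin}(2), $|\nabla g|_{0,-1/2}^2\le C\langle\N g,g\rangle$. Take $g=m(D)^{1/2}f$. By (F1), $m(D)^{1/2}[\N,m(D)^{1/2}]\in\Psi^1$. Using also $0\le m-1\le\nu|\xi|$, we find
\begin{align*}
|\nabla f|_0^2&\le C\langle\N f,m(D)f\rangle+C|f|_1|f|_0\\
&\le C\big(\langle\N f,f\rangle+\nu|\N f|_0|\nabla f|_0+|f|_1|f|_0\big).
\end{align*}
Young's inequality gives $|f|_1^2\le C\langle(1+\K)f,f\rangle$, so $|f|_1\le C|(1+\K)f|_{-1}$. Applying this to $\langle D\rangle^{s+1}f$ and commuting, we get
\[
|f|_{s+2}\le C\big(|(1+\K)f|_s+|f|_{s+1}\big).
\]
Iteration and interpolation yield \eqref{ell}.
\end{proof}

We now consider a solution as in Theorem \ref{apriori}, with $\e$ small in terms of $K$. A function is said to be $O(1)$ or $O(\e)$ in a given space if its norm there is at most $C(K)\M$ or $\e C(K)\M$. For a number, $O(\e)$ means a bound $\e C(K)\M^2$.

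One algebraic observation will be used repeatedly. For a vector field $\X$ we have
\[
\nabla_\nu\X=(\nabla\X,0)+\mathbf n\otimes\nu^{-1}\partial_z\X,\qquad \mathbf n=J^{-1}(-\nu\nabla\sigma,1).
\]
A vector is determined by its inner and exterior products with $\mathbf n\neq0$. Hence
\begin{equation}\label{divcurl}
\nu^{-1}\partial_z\X=\mathsf L(\mathbf n)\big(\nabla\X,\ \nabla_\nu\wedge\X,\ \nabla_\nu\cdot\X\big),
\end{equation}
where $\mathsf L(\mathbf n)$ is a linear map depending smoothly on $\mathbf n$.

Let $p_0$ be the harmonic extension of $\zeta$ to $\Omega_*$, so that $\hn p_0=\cH\zeta$. Put $\W_0=\T\zeta$.

\begin{lem}\label{Lbas}
\begin{enumerate}
\item The functions $\U$, $\hn\U$, $\hn\partial_t\U$, $\nabla\eta$, $\partial_z\eta$, $c$, $\W$, $\hn\W$ and $\partial_t\W$ satisfy $[\cdot]\le C(K)$. In particular $J\ge\frac12\inf h$, and
\[
|\fa-1|_{N-5}+|\partial_t\fa|_{N-5}\le\e C(K).
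\]
\item We have $\eta=O(1)$ in $Y^{N,1/2}\cap H^N(S)$, $\nu\hn\eta=O(1)$ in $Y^{N,-1/2}$, and $c=O(1)$ in $H^{N-1}(S)$.
\item In $Y^{N,1/2}$, $p_0=O(1)$ and $p-p_0=O(\e)$. In $Y^{N-1,1/2}$, $\hn p_0$ and $\W_0$ are $O(1)$, while $\hn(p-p_0)$ and $\W-\W_0$ are $O(\e)$.
\end{enumerate}
\end{lem}

\begin{proof}
The bounds on $\eta$ follow from \eqref{ext}, since each $\partial_z$ costs at most a factor $m$. The function $\nu^{-1}w+V\cdot\nabla h$ vanishes at $z=-1$, and its $z$-derivative is $O(1)$ in $H^{N-1}(S)$. Hence $\nu^{-1}w$ is $O(1)$ in $H^{N-1}(S)$, and its trace is $O(1)$ in $H^{N-1}$. Now \eqref{E2} gives $\partial_t\zeta=O(1)$ in $H^{N-1}$, and \eqref{defc} gives the bound on $c$. This proves (2). The same arguments with one derivative less give bounds by $C(K)$.

Let $f=\operatorname{tr}(\nabla_\nu\U)^2$ and $q=\nabla^2h(V,V)$. The divergence of \eqref{E1} gives $\nabla_\nu\cdot\W=-\e f$. Applying $D_t$ to \eqref{E3} shows that the last component of $\sB\W$ equals $\e\nu q$ at $z=-1$. So, if $\varphi|_{z=0}=0$,
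\[
\int\sP\hn p\cdot\hn\varphi=\e\int\big(Jf\varphi+\partial_z(q\varphi)\big)=\e\int\mathbf R\cdot\hn\varphi,
\]
where
\[
\mathbf R=\Big(\nabla r,\ \nu q-\nu\int_{-1}^zr\,dz'\Big),\qquad r=\langle D\rangle^{-2}(Jf+\partial_zq).
\]
The field $\mathbf R$ is $O(1)$ in $Y^N$, and $\|\mathbf R\|_{N-1}\le C(K)$. By the definition of $\Pi$,
\begin{equation}\label{fix}
\hn p=\cH\zeta+\Pi\big(\e\mathbf R-(\sP-\sP_0)\hn p\big).
\end{equation}

We have $\sup_z|\sP-\sP_0|_{N-2}\le\e C(K)$. So \eqref{fix} is a contraction in $Y^0$ and in $Y^{N-2}$, and $\|\W\|_{N-2}\le C(K)$. Apply \eqref{divcurl} to the gradient field $\W$. It bounds $\hn\W$ in $Y^{N-3}$, hence $\W$ in $L^\infty_zH^{N-3}$, and then $\hn\W$ in $L^\infty_zH^{N-4}$. So far only the values of $(\zeta,\U)$ at the given time were used, so these bounds also apply to the initial data.

Next, $\partial_t\U=-\W-\e V\cdot\nabla\U-\e\nu c\,\G$ shows that $\partial_t\U$ and $\hn\partial_t\U$ are bounded in $L^\infty_zH^{N-4}$. Differentiating \eqref{fix} in time, we bound $\partial_t\W$ in $Y^{N-4}$. Differentiating \eqref{divcurl} in time, we bound $\partial_z\partial_t\W$ in $Y^{N-5}$. This proves (1).

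The bounds on $p_0$ and $\W_0$ follow from Lemma \ref{Llin}, \eqref{ext} and \eqref{poinc}. By \eqref{prod} and \eqref{emb}, $\sP-\sP_0$ and $\sA-\sA_0$ are $O(\e)$ in $Y^{N-1,1/2}$. Hence \eqref{fix} and \eqref{prod} give
\[
\|\hn(p-p_0)\|_{N-1,1/2}\le\e C(K)\big(\M+\|\hn p\|_{N-1,1/2}\big).
\]
The last norm is finite, since $p\in H^{N+1/2}(S)$ by elliptic regularity for fixed $\nu$. It can therefore be absorbed. With \eqref{poinc} and $\W=\sA\hn p$ we obtain (3).
\end{proof}

We come to the estimate of highest order. It holds for every scalar operator, and it isolates the only term that is not $O(\e)$.

\begin{lem}\label{Ltop}
Let $\D\in\Psi^N$ be real, scalar and independent of time. Put
\begin{gather*}
Z=\D\zeta,\qquad \dot\eta=\D\eta,\qquad \U^\natural=\D\U-\e J^{-1}\dot\eta\,\partial_z\U,\\
\cE_\D=\int J|\U^\natural|^2+\langle\fa Z,Z\rangle,\qquad \cL_\D=h^{-1}\D^*h\D\,\T-\T\D^*\D .
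\end{gather*}
Then $\cL_\D\in\Psi^{2N,-1/2}$, the function $\cE_\D$ is absolutely continuous, and
\begin{equation}\label{top}
\frac12\frac d{dt}\cE_\D=-(\U,\cL_\D\zeta)_h+O(\e).
\end{equation}
\end{lem}

\begin{proof}
The first claim follows from $\cL_\D=h^{-1}[\D^*,h]\D\T+[\D^*\D,\T]$ and (F1).

It suffices to prove \eqref{top} for $\chi(\iota D)\D$, $0<\iota\le1$. These operators are bounded in $\Psi^N$, so the constants do not depend on $\iota$. The forms $(\U,\cL\zeta)_h$ associated with them are uniformly bounded on $Y^N\times H^N$ and converge on smooth functions. So the integrated form of \eqref{top} passes to the limit $\iota\to0$. We may thus assume that $\D$ is smoothing in $x$, which justifies the integrations by parts below.

We use without comment that $[\D,\hn]=([\D,\nabla],0)\in\Psi^N$. By Lemma \ref{Lbas}(2),
\begin{equation}\label{doteta}
\dot\eta=O(1)\ \text{in }Y^{0,1/2},\qquad \nu\hn\dot\eta=O(1)\ \text{in }Y^{0,-1/2}.
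\end{equation}

\emph{Step 1: the momentum equation.} Apply $\D$ to \eqref{mom} and use \eqref{leib} with $(s,b)=(N-1,0)$. We obtain
\[
D_t\D\U+\e\,\G\,\nu\D c=-\D\W+O(\e)\quad\text{in }Y^0 .
\]
Multiplied by $\nu$, equation \eqref{defc} reads
\[
\nu hc+\e\nu c\,\partial_z\eta=w-\nu\partial_t\eta-\nu zV\cdot\nabla h-\e\nu V\cdot\nabla\eta .
\]
Applying $\D$ and the same estimate gives $\nu J\D c=-\nu D_t\dot\eta+O(1)$ in $Y^0$. Since $\nu\G=\partial_z\U$, and $D_t(J^{-1}\partial_z\U)$ is bounded by $C(K)$, it follows that
\[
D_t\U^\natural=-\D\W+O(\e)\quad\text{in }Y^0 .
\]
Moreover $J(\U^\natural-\D\U)=-\e\nu\dot\eta\,\G$ is $O(\e)$ in $Y^{1,-1/2}$, by \eqref{doteta} and \eqref{emb}. The field $\D\W$ is $O(1)$ in the dual space $Y^{-1,1/2}$. Thus \eqref{transp} and $\sB^T\sC=J$ yield
\begin{equation}\label{step1}
\frac12\frac d{dt}\int J|\U^\natural|^2=-I+O(\e),\qquad I=\int\sB\D\U\cdot\sC\D\W .
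\end{equation}

\emph{Step 2: the factor $\sC\D\W$.} Put
\[
\Theta=\D p-\e\nu W_y\dot\eta,\qquad \Theta_0=\D p_0 .
\]
Then $\Theta|_{z=0}=\fa Z$. By Lemma \ref{Lbas}, \eqref{doteta} and \eqref{emb},
\begin{equation}\label{Theta}
\Theta-\Theta_0=O(\e)\ \text{in }Y^{0,1/2},\qquad \hn(\Theta-\Theta_0)=O(\e)\ \text{in }Y^{-1,1/2}.
\end{equation}
The functions $\Theta_0$ and $\hn\Theta_0$ are $O(1)$ in the same two spaces.

Apply $\D$ to $\hn p=\sC_0\W+\e W_y\,\nu\hn\eta$, and use \eqref{leib} with $(s,b)=(N-1,0)$. Since $\nu\hn W_y$ is bounded, we find
\[
\sC\D\W=\hn\Theta+[\D,\hn]p-[\D,\sC_0]\W+O(\e)\quad\text{in }Y^0 .
\]
By Lemma \ref{Lbas}(3) we may replace $(p,\W)$ by $(p_0,\W_0)$ in the two commutators. As $\hn p_0=\sC_0\W_0$, this gives
\begin{equation}\label{step2}
\sC\D\W=\hn\Theta+\mathbf r_0+O(\e)\quad\text{in }Y^0,\qquad \mathbf r_0=\sC_0\D\W_0-\hn\Theta_0,
\end{equation}
and $\mathbf r_0=O(1)$ in $Y^0$.

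\emph{Step 3: the factor $\sB\D\U$.} We have $\F=\sB_0\U+\e(V\partial_z\eta,\,-\nu V\cdot\nabla\eta)$. By \eqref{prod},
\begin{equation}\label{FF}
\F-\sB_0\U=O(\e)\quad\text{in }Y^{N,-1/2}.
\end{equation}
Use \eqref{leib} with $(s,b)=(N,-\frac12)$, and note that $\nu[\D,\nabla]\eta=O(1)$ in $Y^{1,-1/2}$ by \eqref{emb}. We get
\[
\sB\D\U=\D\F-[\D,\sB_0]\U-\e(V\partial_z\dot\eta,\,-\nu V\cdot\nabla\dot\eta)+O(\e)\quad\text{in }Y^{1,-1/2}.
\]
We pair this identity with $\hn\Theta$, which is $O(1)$ in the dual space.

For the first term, \eqref{weak} with $\varphi=\D^*\Theta$ gives
\begin{align*}
\int\D\F\cdot\hn\Theta&=\langle\partial_tZ,\fa Z\rangle+\int\F\cdot[\D^*,\hn]\Theta\\
&=\frac12\frac d{dt}\langle\fa Z,Z\rangle+\int\sB_0\U\cdot[\D^*,\hn]\Theta_0+O(\e).
\end{align*}
Here we used the bound on $\partial_t\fa$, \eqref{FF} and \eqref{Theta}.

In the second term $[\D,\sB_0]\U=O(1)$ in $Y^1$. So $\Theta$ may be replaced by $\Theta_0$, at the cost of $O(\e)$.

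In the third term the second derivatives of $\dot\eta$ cancel after integration by parts. Since $\dot\eta$ equals $Z$ at $z=0$ and vanishes at $z=-1$,
\begin{align*}
&\int\big(\partial_z\dot\eta\,V\cdot\nabla\Theta-V\cdot\nabla\dot\eta\,\partial_z\Theta\big)\\
&\qquad=-\langle\fa Z,V|_{z=0}\cdot\nabla Z\rangle+\int\Theta\big(\nu^{-1}\partial_zV\cdot\nu\nabla\dot\eta-\partial_z\dot\eta\,\nabla\cdot V\big).
\end{align*}
The boundary term is at most $C(K)\M^2$ after one more integration by parts. So is the last integral, by \eqref{doteta} and \eqref{Theta}. Thus the third term contributes $O(\e)$.

Combining these three computations with \eqref{step2}, we obtain
\[
I=\frac12\frac d{dt}\langle\fa Z,Z\rangle+\ell+O(\e),
\]
where
\[
\ell=\int\sB_0\D\U\cdot\mathbf r_0-\int[\D,\sB_0]\U\cdot\hn\Theta_0+\int\sB_0\U\cdot[\D^*,\hn]\Theta_0 .
\]

\emph{Step 4: the quadratic term.} Expanding the commutators and using $\sB_0^T\sC_0=h$, we find
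\[
\ell=\int h\,\D\U\cdot\D\T\zeta-\int\sB_0\U\cdot\hn\D^*\D p_0 .
\]
The function $\D^*\D p_0$ and the harmonic extension of $\D^*\D\zeta$ have the same trace at $z=0$. Their difference $\varphi$ satisfies
\[
\hn\varphi=[\hn,\D^*\D]p_0+[\D^*\D,\cH]\zeta=O(1)\quad\text{in }Y^{-N,1/2}.
\]
By \eqref{weak}, $\int\F\cdot\hn\varphi=0$. Hence \eqref{FF} gives $\int\sB_0\U\cdot\hn\varphi=O(\e)$. Since $\sB_0^T\cH=h\T$, we conclude that $\ell=(\U,\cL_\D\zeta)_h+O(\e)$. With \eqref{step1} this proves \eqref{top}.
\end{proof}

For a general $\D$, the quadratic term in \eqref{top} limits the estimate to times of order one. For $\D=\D_*$ it can be removed.

\begin{lem}\label{Lcor}
There is an operator $\mathcal R$, independent of time and symmetric for $(\cdot,\cdot)_h$, such that
\[
\|\mathcal R\X\|_{s}\le C_s\|\X\|_{s+2N-1}\quad(s\in\R),\qquad \mathcal R\T=\cL_{\D_*}.
\]
Consequently
\begin{equation}\label{cor}
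\frac d{dt}\Big(\cE_{\D_*}-(\mathcal R\U,\U)_h\Big)=O(\e).
\end{equation}
\end{lem}

\begin{proof}
Write $\cL=\cL_{\D_*}$. The operators $\T$ and $\N$ have $\nabla$ as a right factor, and $\D_*^2-1$ is a polynomial in $\N$ without constant term. So $\cL=\cL_1\nabla$ for a pseudodifferential operator $\cL_1$ with uniform symbol bounds. Since $\cL\in\Psi^{2N,-1/2}$, the operator
\[
\cL_2=\cL_1\chi(D)+\cL\,(1-\chi(D))\Delta^{-1}\nabla\cdot
\]
belongs to $\Psi^{2N-1,-1/2}$, and $\cL=\cL_2\nabla$. By Lemma \ref{Llin}(2),
\[
\mathcal S:=\cL_2\mathcal J\sC_0\in\Psi^{2N-1},\qquad \mathcal S\T=\cL .
\]

For $\psi,\psi'\in H^\infty$ we have
\[
(\mathcal S\T\psi,\T\psi')_h=(\D_*\T\psi,\D_*\T\psi')_h-\langle\N\D_*^2\psi,\psi'\rangle .
\]
This is symmetric in $\psi$ and $\psi'$, because $\D_*$ commutes with $\N$. Let $\mathcal S^\dagger$ be the adjoint of $\mathcal S$ for $(\cdot,\cdot)_h$. Lemma \ref{Llin}(3) then gives $\Q\mathcal S\Q=\Q\mathcal S^\dagger\Q$. Therefore
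\[
\mathcal R=\mathcal S\Q+\Q\mathcal S^\dagger-\Q\mathcal S\Q
\]
is symmetric and has the stated bounds. As $\Q\T=\T$, it satisfies $\mathcal R\T=\mathcal S\T=\cL$.

By \eqref{mom} and Lemma \ref{Lbas}, $\partial_t\U=-\T\zeta+O(\e)$ in $Y^{N-1}$. Since $\mathcal R$ maps $Y^{N-1}$ to $Y^{-N}$ and $\U=O(1)$ in $Y^N$,
\[
\frac12\frac d{dt}(\mathcal R\U,\U)_h=(\mathcal R\partial_t\U,\U)_h=-(\cL\zeta,\U)_h+O(\e).
\]
Subtracting this from \eqref{top} gives \eqref{cor}.
\end{proof}

It remains to control the vertical derivatives. Let $\omega=\nabla_\nu\wedge\U$ be the vorticity.

\begin{lem}\label{Lvort}
We have
\begin{gather}
\|\omega(t)\|_{H^{N-1}(S)}^2\le\|\omega(0)\|_{H^{N-1}(S)}^2+\e C(K)\int_0^t\M^2\,dt',\label{vort}\\
\M\le C\big(|\zeta|_N+\|\U\|_N+\|\omega\|_{H^{N-1}(S)}\big)+\e C(K)\M .\label{rec}
\end{gather}
\end{lem}

\begin{proof}
By \eqref{E1}, $D_t\omega$ is $\e$ times a bilinear expression in $\omega$ and $\nabla_\nu\U$. This is $O(\e)$ in $H^{N-1}(S)$. The field $(V,c)$ is tangent to $\partial S$. It is $O(1)$ in $H^{N-1}(S)$, and its $W^{1,\infty}$ norm, like that of $\omega$, is at most $C(K)$. The usual $H^{N-1}$ estimate for the transport equation gives \eqref{vort}.

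Let $\mathbf n_0$ be the value of $\mathbf n$ for $\e=0$. Then $\mathbf n-\mathbf n_0=O(\e)$ in $H^{N-1}(S)$, and \eqref{divcurl} gives
\[
\G=\mathsf L(\mathbf n_0)(\nabla\U,\omega,0)+O(\e)\quad\text{in }H^{N-1}(S).
\]
For $0\le k\le N-1$ it follows that
\[
\|\partial_z^k\G\|_{N-1-k}\le C\sum_{j\le k}\|\partial_z^j\U\|_{N-j}+C\|\omega\|_{H^{N-1}(S)}+\e C(K)\M .
\]
Since $\partial_z^{k+1}\U=\nu\partial_z^k\G$, induction on $k$ proves \eqref{rec}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{apriori}]
The lower bounds on the depth and on $\fa$ are in Lemma \ref{Lbas}. By \eqref{transp}, \eqref{mom} and \eqref{weak} with $\varphi=p$, the energy $\int J|\U|^2+|\zeta|_0^2$ is conserved. Hence $\|\U\|_0+|\zeta|_0\le C\M(0)$.

By Lemmas \ref{Lbas} and \ref{Lcor},
\[
\cE_{\D_*}=(\D_*\U,\D_*\U)_h+|\D_*\zeta|_0^2+O(\e),\qquad |(\mathcal R\U,\U)_h|\le C\|\U\|_N\|\U\|_{N-1}.
\]
We integrate \eqref{cor}, use \eqref{ell} for $\zeta$ and for $\U(\cdot,z)$, and interpolate $\|\U\|_{N-1}$ between $\|\U\|_N$ and $\|\U\|_0$. Adding \eqref{vort} and using \eqref{rec}, we arrive at
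\[
\M(t)^2\le C\M(0)^2+\e C(K)\Big(\M(0)^2+\M(t)^2+\int_0^t\M^2\,dt'\Big).
\]
If $\e$ is small in terms of $K$, the term $\M(t)^2$ on the right is absorbed. Gronwall's lemma completes the proof.
\end{proof}

\section{Rigid-lid limit}

We now pass to the limit $\e\to0$. The point is that, modulo a gradient, the nonlinear term is the product of a weakly convergent velocity and a strongly convergent vorticity.

\begin{proof}[Proof of the convergence part of Theorem \ref{main}]
We work in $S$ with the time $\tau=\e t\in[0,T]$. Since $\sigma-zh=O(\e)$ in $W^{1,\infty}$, weak limits in $S$ correspond to weak limits in $\Omega_*$ under the map $y=zh(x)$.

By \eqref{bound}, along a subsequence $(\zeta,\U)\rightharpoonup(\bar\zeta,\bar\U)$ weakly-$*$ in $L^\infty(0,T;H^N)$. The bounded functions $\partial_t\zeta=\e\partial_\tau\zeta$ and $\partial_t\eta=\e\partial_\tau\eta$ tend weakly to zero. At $z=0$ the horizontal part of \eqref{mom} reads
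\[
\e\partial_\tau V+\e V\cdot\nabla V+\fa\nabla\zeta=0 .
\]
Hence $\nabla\bar\zeta=0$, and so $\bar\zeta=0$.

Put $\mathbf u=\sC\U$ and
\[
\mathbf c=(V,\nu c)=J^{-1}(\F-\nu\partial_t\eta\,\mathbf e_z),\qquad
\Xi_{ki}=\hn_k\mathbf u_i-\hn_i\mathbf u_k .
\]
The map $\mathbf Y=(x,\nu\sigma)$ satisfies $D_t\mathbf Y=\e\U$ and $\mathbf u_i=\U\cdot\hn_i\mathbf Y$. From this and \eqref{mom} we obtain
\begin{equation}\label{lamb}
\partial_\tau\mathbf u_i+\sum_k\mathbf c_k\Xi_{ki}+\hn_i\Big(\frac p\e-\frac12|\U|^2+\mathbf c\cdot\mathbf u\Big)=0 .
\end{equation}
Moreover $\Xi=\sC\omega\sC^T$, where $\omega_{ki}=(\nabla_\nu)_kU_i-(\nabla_\nu)_iU_k$. The functions $\partial_t\omega$ and $\partial_t\sC$ are $O(\e)$ in $L^2(S)$. So $\Xi$ is bounded in $L^\infty(0,T;H^{N-1}(S))$ and $\partial_\tau\Xi$ is bounded in $L^\infty(0,T;L^2(S))$. By the Arzel\`a--Ascoli theorem, a subsequence of $\Xi$ converges in $C([0,T];L^2_{\rm loc}(\bar S))$. The product $\mathbf c_k\Xi_{ki}$, which is bounded in $L^2$, therefore converges weakly to the product of the limits.

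Let $(\varphi_x,\varphi_z)\in H^1(S)$ satisfy $\nabla\cdot\varphi_x+\partial_z\varphi_z=0$, with $\varphi_z=0$ on $\partial S$. The field $\boldsymbol\varphi=(\varphi_x,\nu\varphi_z)$ is orthogonal to the gradient in \eqref{lamb}. Hence
\begin{equation}\label{test}
\int\mathbf u(\tau)\cdot\boldsymbol\varphi=\int\mathbf u(0)\cdot\boldsymbol\varphi-\int_0^\tau\!\!\int\sum_{k,i}\mathbf c_k\Xi_{ki}\boldsymbol\varphi_i\,d\tau',
\end{equation}
and we can pass to the limit in each term.

Suppose first that $\nu_*>0$. The limit of \eqref{weak} says that $\bar\U$ is divergence free in $\Omega_*$ and tangent to the boundary. The limits of $\mathbf u$, $\mathbf c$ and $\Xi$ are $\sC_0\bar\U$, $\sA_0^T\bar\U$ and $\sC_0\bar\omega\sC_0^T$, where $\bar\omega$ is the vorticity of $\bar\U$. Choose the test field so that its limit is $\sB_0\X$, with $\X$ divergence free in $\Omega_*$ and tangent to the boundary. Then \eqref{test} becomes
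\[
\int_{\Omega_*}\bar\U(\tau)\cdot\X=\int_{\Omega_*}\bar\U^\ini\cdot\X-\int_0^\tau\!\!\int_{\Omega_*}\sum_{k,i}\bar U_k\bar\omega_{ki}X_i\,d\tau' .
\]
This is the weak form of \eqref{lid} with the stated initial value.

Suppose next that $\nu_*=0$. The proof of Lemma \ref{Lbas} shows that $w$ and $\partial_zV$ are $O(\nu)$. Hence $\bar\U=(v(\tau,x),0)$, and $\bar V^\ini$ does not depend on $z$. Taking $\varphi$ independent of $z$ in \eqref{weak} gives $\nabla\cdot(hv)=0$. In \eqref{test} take $\varphi_z=0$ and $\varphi_x=hX(x)$ with $\nabla\cdot(hX)=0$. The vertical component $\nu c$ of $\mathbf c$ tends to zero, and the horizontal entries of $\Xi$ tend to $\partial_kv_i-\partial_iv_k$. We obtain
\[
\langle v(\tau),hX\rangle=\langle\bar V^\ini,hX\rangle-\int_0^\tau\langle v\cdot\nabla v,hX\rangle\,d\tau' .
\]
This is the weak form of \eqref{lake} with the stated initial value.

In both cases the limit is Lipschitz in space. The $L^2$ energy estimate for the difference of two solutions, with the weight $h$ in the second case, shows that it is unique. Hence the whole sequence converges.
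\end{proof}

\end{document}
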